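\documentclass{article}
\usepackage{amsmath}
\usepackage{latexsym}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{Example}[thm]{Example}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{example}{\begin{Example}\rm}{\end{Example}}
\newenvironment{rem}{\begin{Remark}\rm}{\end{Remark}}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newenvironment{proof}{{\noindent\bf Proof.}}%
 {\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\mto}{\mapsto}
\newcommand{\sub}{\subseteq}
\newcommand{\wb}{\overline}
\DeclareMathOperator{\id}{id}
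\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\LUC}{LUC}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\Aut}{Aut}
\begin{document}
\begin{center}
{\bf\Large Quasi-invariant measures and a Gelfand--Raikov\\[2mm]
theorem for nuclear tame Lie groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
\noindent
Let $G$ be a second countable Fr\'{e}chet-Lie group which is tame in
Hamilton's sense and has a nuclear Lie algebra. We construct a substitute
for Haar measure on~$G$. In particular, if $G=\bigcap_n G_n$ is also a strong
ILB-Lie group, then each $G_n$ carries a probability measure which is
quasi-invariant under left and right translation by all elements of~$G$.
This applies to the groups of volume-preserving, symplectic, Hamiltonian and
contact diffeomorphisms of closed manifolds. We deduce that $G$ embeds in the
unitary group of a Hilbert space, that its irreducible unitary
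representations separate points, and that every continuous unitary
representation on a separable Hilbert space is a direct integral of
irreducible ones. Mackey's point realization theorem holds as well. Among
tame Fr\'{e}chet spaces, the nuclear ones are exactly those on which every
connected tame Lie group satisfies the Gelfand--Raikov theorem.\vspace{2mm}
\end{abstract}
{\bf Classification:} 22E65 (primary); 22E66, 28C10, 43A35, 46A11, 58D05, 58D20.

\section{Introduction and statement of the results}
The classical Lie groups of diffeomorphisms are strong ILB-Lie groups in the
sense of Omori~\cite{Omo}. Such a group is an intersection
$G=\bigcap_{n}G_n$ of topological groups which are Banach manifolds,
typically its $C^n$- or Sobolev completions. Differential equations on these
groups behave as in finite dimensions: Gl\"{o}ckner and Suri~\cite{GaS}
proved that all of them are $L^1$-regular.

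The other analytic pillar of finite-dimensional Lie theory is Haar measure.
It provides a faithful unitary representation, the decomposition of unitary
representations into irreducible ones, and the Gelfand--Raikov theorem that
irreducible unitary representations separate points. In infinite dimensions
there is no Haar measure. Indeed, a Polish group with a Borel probability
measure equivalent to all of its left translates is locally
compact~\cite{Ma1}. The best one can hope for is a measure on a larger
group, such as~$G_n$, which is \emph{quasi-invariant} under~$G$, that is,
equivalent to its translates by elements of~$G$. For the additive group of a
nuclear Fr\'{e}chet space, Gaussian measures have this property, and the
Bochner--Minlos theorem gives a complete harmonic analysis~\cite{GaV}. For
non-abelian groups, quasi-invariant measures have been constructed for
particular classes, using their special structure. We give a general
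construction.

\begin{numba}\label{thesett}
A \emph{nuclear tame Lie group} is a second countable Lie group~$G$ which is
tame in the sense of Hamilton~\cite{Ham} (see Section~\ref{sec-tame}) and
whose modeling space~$E$ is nuclear. Second countability is automatic if $G$
is connected. Using a chart, we identify an identity neighbourhood of $G$
with a $0$-neighbourhood in~$E$.

A homomorphism $j\colon G\to H$ to a topological group is \emph{of finite
order} if there is a continuous norm $\|\cdot\|$ on~$E$ such that
$j(x)\to e$ as $\|x\|\to 0$. This holds whenever $H$ is a Banach manifold and
$j$ is~$C^1$ (see~\ref{lip}). For instance, the inclusions $G\to G_n$ of a
strong ILB-Lie group are of finite order (cf.\ \cite[Lemma~5.4]{GaS}).
\end{numba}
The first main result provides the measures.

\begin{thm}\label{thm-measure}
Let $G$ be a nuclear tame Lie group and $j\colon G\to H$ be a homomorphism of
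finite order to a completely metrizable topological group. Then there is a
Borel probability measure $\mu$ on $\wb{j(G)}$ such that:
\begin{itemize}
\item[\rm(a)] For every $g\in G$, the left and right translates of $\mu$ by
$j(g)$ are equivalent to~$\mu$. They depend continuously on~$g$ in the total
variation norm.
\item[\rm(b)] $\mu$ has full support and is invariant under inversion.
\end{itemize}
In particular, if $G=\bigcap_nG_n$ is also a strong ILB-Lie group, then each
$G_n$ carries a probability measure which is left and right quasi-invariant
under~$G$.
\end{thm}
The construction has an intrinsic version which needs no completion of~$G$
(Corollary~\ref{means}). It yields the basic theorems of non-commutative
harmonic analysis. Unitary groups carry the strong operator topology, and
continuity of representations refers to this topology.

\begin{thm}\label{thm-reps}
Every nuclear tame Lie group~$G$ has the following properties.
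\begin{itemize}
\item[\rm(a)] For each identity neighbourhood~$U$, there is a continuous
positive definite function $\varphi$ on~$G$ with $\varphi(e)=1$ which vanishes
outside~$U$. As a topological group, $G$ is isomorphic to a closed subgroup
of $\UU(\ell^2)$.
\item[\rm(b)] Every continuous unitary representation of~$G$ on a separable
Hilbert space is a direct integral of irreducible continuous unitary
representations.
\item[\rm(c)] The irreducible continuous unitary representations separate the
points of~$G$.
\end{itemize}
\end{thm}
Nuclearity is the exact condition on the modeling space. The necessity in
the next statement is due to M. and W. Banaszczyk~\cite{BaB}.

\begin{cor}\label{sharp}
A tame Fr\'{e}chet space $E$ is nuclear if and only if, for every connected
tame Lie group modeled on~$E$, the irreducible continuous unitary
representations separate points.
\end{cor}
Mackey's point realization theorem~\cite{Ma2} is another consequence of Haar
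measure. It fails for $\UU(\ell^2)$ and for $C([0,1],\UU(1))$
(see~\cite{GTW,MoS}), but it extends to our groups. For a standard
probability space $(Y,\lambda)$, let $\Aut(Y,\lambda)$ be the automorphism
group of its measure algebra, with the topology induced by
$\UU(L^2(Y,\lambda))$.

\begin{thm}\label{thm-mackey}
Let $G$ be a nuclear tame Lie group. Up to an isomorphism of measure
algebras, every continuous homomorphism $G\to\Aut(Y,\lambda)$ comes from a
continuous action of~$G$ on a compact metrizable space with an invariant
probability measure.
\end{thm}
Here are some groups to which the theorems apply. In the first two examples,
$M$ is a compact smooth manifold without boundary.

\begin{example}\label{exa-diff}
The group $\Diff(M)$ and the subgroup preserving a volume form are tame Lie
groups \cite[II.2.3 and III.2.5]{Ham}. So are the groups of symplectic,
Hamiltonian and (co-oriented) contact diffeomorphisms. In fact, their
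standard charts (see \cite[\S43]{KaM}) and the inverses of these are built
from non-linear differential operators, composition and inversion, and hence
are smooth tame maps. The modeling spaces are $C^\infty(M)$ and the spaces of
closed or exact $1$-forms, which are tame by Hodge theory. All of these spaces
are nuclear.

Let $G$ be one of these groups and $k\geq 1$. By Theorem~\ref{thm-measure},
the closure of~$G$ in the group of $C^k$-diffeomorphisms carries a fully
supported probability measure which is left and right quasi-invariant
under~$G$.
\end{example}

\begin{example}\label{exa-map}
If $K$ is a connected finite-dimensional Lie group, then $C^\infty(M,K)$ is
a nuclear tame Lie group, by \cite[II.2.2 and II.2.3]{Ham}. Thus each
$C^k(M,K)$ with $k<\infty$ carries a probability measure which is
quasi-invariant under $C^\infty(M,K)$. The dimension of~$M$ is arbitrary, and
$K$ need not be compact.
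\end{example}

\begin{example}\label{exa-abelian}
If $G$ is the additive group of a nuclear tame Fr\'{e}chet space, then
Theorem~\ref{thm-reps}\,(b) is the spectral form of the Bochner--Minlos
theorem. Thus (b) can be regarded as a non-commutative version of the latter.
\end{example}
Among earlier results, the closest is due to Shavgulidze~\cite{Sha}. He
constructed measures on the full group of $C^k$-diffeomorphisms of a manifold
which are quasi-invariant under smoother diffeomorphisms, by pulling back a
Gaussian measure along a specially designed non-linear differential operator.
Using these measures, Shimomura~\cite{Shi} decomposed unitary representations
of diffeomorphism groups into irreducibles, under an additional condition on
the representation. For Wiener and heat kernel measures on loop groups, see
\cite{MaM,Dri}; for further classes of groups, see \cite{DaS,Bog,Kos}.
Semibounded representations of general Lie groups are disintegrated
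in~\cite{NSZ}. To our knowledge, Theorem~\ref{thm-measure} is new already for
the volume-preserving, symplectic, Hamiltonian and contact groups.

Our measure arises from a random infinite product $\xi_1\xi_2\xi_3\cdots$
whose factors have decreasing size and increasing frequency. A left
translation by~$g$ is compensated by changing the factors one after another.
Each change is much smaller than the random fluctuation of the factor, and
so it hardly affects the law. The idea of hiding a discrepancy in the noise
is taken from the method of asymptotic coupling for stochastic partial
differential equations (see \cite{Hai}, and \cite{KNS} for a combination with
Newton's method). Smoothing operators are used as in Nash--Moser
theory~\cite{Ham}. Tameness is not among the axioms for strong ILB-Lie groups,
and we do not know whether the theorems hold for all regular Lie groups
modeled on nuclear Fr\'{e}chet spaces.

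\section{Preliminaries and notation}
We write $\N=\{1,2,\ldots\}$ and $\N_0=\N\cup\{0\}$. Calculus and Lie groups
are as in \cite{GaN,Ham}. The letter~$C$ denotes constants which may change
from line to line.

\begin{numba}\label{lip}
Let $f$ be a $C^1$-map from an open $0$-neighbourhood in a locally convex
space~$E$ to a locally convex space~$F$, and $\beta$ be a continuous seminorm
on~$F$. As $df$ is continuous at $(0,0)$, there is a continuous seminorm
$\alpha$ on~$E$ such that $f$ is defined on the unit ball of~$\alpha$ and
$\beta(df(x,v))\leq\alpha(v)$ for $x$ in this ball and $v\in E$. Hence
\[
\beta(f(x)-f(y))\leq\alpha(x-y)\quad\mbox{if $\,\alpha(x),\alpha(y)\leq1$.}
\]
If $f$ is $C^2$, we can also achieve
$\beta(d^2f(x,v,v'))\leq\alpha(v)\alpha(v')$ for $\alpha(x)\leq 1$.
\end{numba}

\begin{numba}\label{tv}
The total variation norm of a signed measure $\mu$ is denoted by $\|\mu\|$.
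It does not increase under push-forward. On a countable product of measurable
spaces, it is the supremum of the norms of the finite-dimensional marginals.
For probability measures, we therefore have
$\|\bigotimes_l\mu_l-\bigotimes_l\nu_l\|\leq\sum_l\|\mu_l-\nu_l\|$.
\end{numba}

\begin{numba}\label{complete}
A topological group which is locally homeomorphic to a Fr\'{e}chet space is
completely metrizable. A completely metrizable group is complete in its
two-sided uniformity: if $h_i^{-1}h_l\to e$ and $h_lh_i^{-1}\to e$ as
$i,l\to\infty$, then $(h_i)$ converges.
\end{numba}

\begin{numba}\label{luc}
Let $\LUC(G)$ be the $C^*$-algebra of all bounded functions $f\colon G\to\C$
such that $\sup_{x\in G}|f(xy)-f(x)|\to0$ as $y\to e$. A \emph{mean} is a
state~$m$ of $\LUC(G)$. We say that $m$ is \emph{concentrated on}
$U\sub G$ if $|m(f)|\leq\sup_U|f|$ for all~$f$. For $g\in G$, the mean $g.m$
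is defined by $(g.m)(f):=m(x\mto f(gx))$.
\end{numba}

\section{The setting of Hamilton}\label{sec-tame}
We recall the definitions from \cite[Part~II]{Ham}. A \emph{grading} of a
Fr\'{e}chet space is an increasing sequence of seminorms
$(\|\cdot\|_n)_{n\in\N_0}$ defining its topology. A continuous map~$f$ between
open subsets of graded spaces is \emph{tame} if each point has a
neighbourhood on which $\|f(x)\|_n\leq C_n(1+\|x\|_{n+r})$ for all
$n\geq n_0$, with suitable $r$, $n_0$ and~$C_n$. For a linear map, the
summand~$1$ can be omitted after increasing~$n_0$. Given a Banach space~$B$,
let $\Sigma(B)$ be the space of all sequences $(x_l)_{l\in\N_0}$ in~$B$ for
which the norms $\sum_le^{nl}\|x_l\|$ are finite. A graded space~$E$ is
\emph{tame} if there are tame linear maps $L\colon E\to\Sigma(B)$ and
$L'\colon\Sigma(B)\to E$ with $L'L=\id_E$. A \emph{tame Lie group} is a Lie
group modeled on a tame space whose chart changes and group operations are
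tame, together with all of their derivatives.

\begin{numba}\label{abc}
Let $G$ be a nuclear tame Lie group. We identify an open identity
neighbourhood with an open subset of~$E$ by a tame chart taking $e$ to~$0$.
Products and inverses refer to~$G$, sums and norms to~$E$. Apart from
nuclearity, we shall only use the following: There are norms
$\|\cdot\|_0\leq\|\cdot\|_1\leq\cdots$ defining the topology of~$E$, linear
maps $S_t\colon E\to E$ for $t\geq1$, and constants~$C_n$ such that:
\begin{itemize}
\item[(a)] $\|S_tx\|_n\leq C_nt^{n+1}\|x\|_0$ for all $n\in\N_0$.
\item[(b)] $\|x-S_tx\|_m\leq C_nt^{m+1-n}\|x\|_n$ for all $n>m\geq 0$.
\item[(c)] The map $q(x,y,z):=x^{-1}yz\in E$ is defined and smooth on a
neighbourhood of the set where $\|x\|_0,\|y\|_0,\|z\|_0\leq1$. On this set,
\[
\|q(x,y,z)\|_n\leq C_n\big(1+\|x\|_{n+1}+\|y\|_{n+1}+\|z\|_{n+1}\big)
\quad\mbox{for all $n\in\N_0$.}
\]
\end{itemize}
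Let $E_0$ be the completion of $(E,\|\cdot\|_0)$, a separable Banach space.
By~(a), each $S_t$ extends to a continuous linear map $E_0\to E$ which still
satisfies~(a).
\end{numba}

\begin{rem}
To obtain~\ref{abc} from the definitions, first replace $\|x\|_n$ with
$\|Lx\|_n$. This does not change the class of tame maps. Let $P_t$ replace
the entries $x_l$ with $e^l>t$ of a sequence in $\Sigma(B)$ by~$0$, and set
$S_t:=L'P_tL$. There are $r\geq1$ and $n_0$ such that, for
$m,n\geq n_0$,
\begin{align*}
\|S_tx\|_n&\leq C\|P_tLx\|_{n+r}\leq Ct^{n+r-m}\|x\|_m
&&\mbox{if $m\leq n+r$,}\\
\|x-S_tx\|_m&\leq C\|(1-P_t)Lx\|_{m+r}\leq Ct^{m+r-n}\|x\|_n
&&\mbox{if $n\geq m+r$.}
\end{align*}
After increasing $r$ and~$n_0$, the map~$q$ satisfies tame estimates with the
same $r$ and~$n_0$ on a $\|\cdot\|_{n_0}$-ball of some radius $2c>0$. Now use
the norms $c^{-1}\|\cdot\|_{n_0+rn}$ and the operators $S_{t^{1/r}}$.
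\end{rem}

\section{Lemmas concerning measures and smoothing operators}
We keep the notation of~\ref{abc}. Nuclearity enters only through the first
lemma.

\begin{la}\label{noise}
There are $k\in\N$, $C>0$ and a Borel probability measure~$\nu$ on~$E_0$,
supported by a compact subset~$Q$ of the closed unit ball, such that
\[
\|\nu(\,\cdot\,-x)-\nu\|\leq C\|x\|_k\quad\mbox{for all $x\in E$.}
\]
\end{la}
\begin{proof}
As $E$ is nuclear, its topology is defined by an increasing sequence of
Hilbert norms whose linking maps are Hilbert--Schmidt, and we may assume that
the first one dominates $\|\cdot\|_0$. The singular values of a product of four
Hilbert--Schmidt operators lie in $\ell^{1/2}$. The Schmidt decomposition of
such a product gives an expansion
\[
x=\sum_lc_l^2\lambda_l(x)e_l\quad\mbox{in $E_0$, for all $x\in E$,}
\]
where $\|e_l\|_0\leq1$, $c_l>0$, $\sum_lc_l\leq1$, and the $\lambda_l$ are
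linear functionals with $|\lambda_l(x)|\leq C\|x\|_k$ for some fixed $k$
and~$C$. Let $\nu$ be the law of $\sum_lc_lu_le_l$, where the $u_l$ are
independent and uniformly distributed on $[-1,1]$. The set $Q$ of all such sums
is a continuous image of a compact cube. Translation by~$x$ amounts to
replacing $u_l$ with $u_l+c_l\lambda_l(x)$. This changes the law of~$u_l$ by
at most $c_l|\lambda_l(x)|$ in norm. Now use~\ref{tv}.
\end{proof}
From now on, let $\Omega:=Q^\N$ and $\bP:=\nu^{\otimes\N}$. We also regard
$\bP$ as a measure on~$E_0^\N$.

\begin{la}\label{shift}
For $i\in\N$, let $h_i\colon\Omega\to E$ be a continuous map such that
$h_i(w)$ depends only on $w_1,\ldots,w_{i-1}$. Define
$\Theta\colon\Omega\to E_0^\N$ by $\Theta(w):=(w_i+h_i(w))_{i\in\N}$. Then
\[
\|\Theta_*\bP-\bP\|\leq C\sum_{i=1}^\infty\sup_{w\in\Omega}\|h_i(w)\|_k.
\]
\end{la}
\begin{proof}
Let $\Theta^{(i)}(w):=(\Theta(w)_1,\ldots,\Theta(w)_i,w_{i+1},w_{i+2},\ldots)$
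for $i\in\N_0$. Given $i\geq 1$, fix $w_1,\ldots,w_{i-1}$. Then $h_i$ is
constant, and the first $i-1$ components of $\Theta^{(i)}$ and
$\Theta^{(i-1)}$ are the same constants. The remaining components have the laws
$\nu(\,\cdot\,-h_i)\otimes\nu\otimes\cdots$ and
$\nu\otimes\nu\otimes\cdots$, respectively. Applying Lemma~\ref{noise} and
integrating over $w_1,\ldots,w_{i-1}$, we get
$\|\Theta^{(i)}_*\bP-\Theta^{(i-1)}_*\bP\|\leq C\sup\|h_i\|_k$. Since the first
$i$ components of $\Theta$ and $\Theta^{(i)}$ agree, the assertion follows
from~\ref{tv}.
\end{proof}
With the constants from~\ref{abc}, we define
\[
K_t:=\{x\in E\colon\|x\|_0\leq1\mbox{ and }\|x\|_n\leq C_nt^{n+1}
\mbox{ for all }n\in\N\}.
\]
These sets increase with~$t$, and
\begin{equation}\label{inK}
S_tx\in K_t\quad\mbox{if $x\in E_0$, $\,\|x\|_0\leq1\,$ and $\,\|S_tx\|_0\leq1$.}
\end{equation}
One should think of $K_t$ as the elements of frequency at most~$t$. The next
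lemma says that the group operations hardly increase frequencies.

\begin{la}\label{gap}
There are numbers $\tau_1<\tau_2<\cdots$ and a function $t\mto t^+$ on
$[\tau_1,\infty[$ such that, for all $l\in\N$ and $t\geq\tau_l$,
\[
2t\leq t^+\leq t^{1+1/l}
\]
and
\[
\|(1-S_{t^+})\,q(x,y,z)\|_l\leq t^{-l}\quad\mbox{for all $x,y,z\in K_t$.}
\]
\end{la}
\begin{proof}
Fix~$l$ and let $T:=t^{1+1/l}$. For $N>l$ and $x,y,z\in K_t$, conditions (b)
and (c) of~\ref{abc} give
\[
\|(1-S_T)q(x,y,z)\|_l\leq C\,T^{l+1-N}t^{N+2}
=C\,t^{\,2+(l+1)^2/l-N/l},
\]
where $C$ depends only on~$N$. For large~$N$, the exponent is less than~$-l$.
So the left hand side is at most $t^{-l}$ for all $t\geq\tau_l$, say. We may
choose the $\tau_l$ strictly increasing with $\tau_l\geq2^l$. Then
$t^+:=t^{1+1/l}$ for $t\in[\tau_l,\tau_{l+1}[$ has the required properties.
\end{proof}

\begin{la}\label{taylor}
There are $p\geq k$ and $C>0$ such that
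\begin{align}
\|q(x,y,z)-q(x',y,z')\|_0&\leq C\big(\|x-x'\|_p+\|z-z'\|_p\big),\label{L1}\\
\|q(z+u,y,z)-(y-u)\|_0&\leq
C\big(\|y\|_p+\|u\|_p\big)\big(\|z\|_p+\|y\|_p+\|u\|_p\big)\label{L2}
\end{align}
whenever all variables are sufficiently small with respect to $\|\cdot\|_p$.
\end{la}
\begin{proof}
The first estimate follows from~\ref{lip}. The smooth map
$f(z,y,u):=q(z+u,y,z)$ satisfies $f(z,0,0)=0$ and $df(0,(0,y,u))=y-u$. Hence
\[
f(z,y,u)-(y-u)=\int_0^1\Big(df\big((z,\theta y,\theta u),(0,y,u)\big)
-df\big(0,(0,y,u)\big)\Big)\,d\theta.
\]
The bound for $d^2f$ in~\ref{lip} now gives~(\ref{L2}).
\end{proof}

\section{A coupling of random products}
All of our theorems will be deduced from the following proposition. Let $D$
be the closed ball of radius~$2$ around $0$ in~$E_0$.

\begin{prop}\label{technical}
Let $s\in\N$ and $\delta>0$. There are continuous maps $X_i\colon D^\N\to G$
for $i\in\N_0$, an identity neighbourhood $V\sub G$, and continuous maps
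$\Theta_g\colon\Omega\to D^\N$ for $g\in V$, such that:
\begin{itemize}
\item[\rm(a)] For each $w\in D^\N$, the $X_i(w)$ lie in the chart domain,
satisfy $\|X_i(w)\|_s\leq\delta$, and form a Cauchy sequence with respect to
$\|\cdot\|_s$.
\item[\rm(b)] For each $g\in V$,
\[
X_i(\Theta_g(w))^{-1}\,g\,X_i(w)\to e\quad\mbox{in $G$ as $i\to\infty$,}
\]
uniformly in $w\in\Omega$.
\item[\rm(c)] $\ve(g):=\|(\Theta_g)_*\bP-\bP\|\to0$ as $g\to e$.
\end{itemize}
\end{prop}
Note that the convergence in~(b) takes place in the topology of~$G$, although
the $X_i(w)$ need not converge in~$G$. This allows us to treat arbitrary
continuous representations, by means of the next result.

\begin{cor}\label{means}
For each identity neighbourhood $U\sub G$, there is a mean~$m$ concentrated
on~$U$ such that $\|g.m-m\|\to0$ as $g\to e$.
\end{cor}
\begin{proof}
Choose $s$ and $\delta$ such that $U$ contains the closed $\|\cdot\|_s$-ball of
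radius~$\delta$. With a free ultrafilter $\omega$ on~$\N$, set
\[
m(f):=\lim_{i\to\omega}\int f(X_i(w))\,d\bP(w)\quad\mbox{for $f\in\LUC(G)$.}
\]
This is a mean concentrated on~$U$. For $g\in V$, part~(b) shows that
$f(gX_i(w))-f(X_i(\Theta_g(w)))\to0$ uniformly on~$\Omega$. Hence
\[
(g.m)(f)=\lim_{i\to\omega}\int f\circ X_i\;d\big((\Theta_g)_*\bP\big),
\]
and so $\|g.m-m\|\leq\ve(g)$.
\end{proof}

\section{Proof of Proposition~\ref{technical}}

\begin{numba}\label{params}
Let $p$ be as in Lemma~\ref{taylor}. We may increase~$s$ and
decrease~$\delta$. By~\ref{lip}, we may thus assume that $s\geq p$,
$\delta\leq1$, and
\begin{equation}\label{L3}
\|q(x,y,z)-q(x,y',z)\|_p\leq C\|y-y'\|_s
\end{equation}
whenever $x,y,y',z$ have $\|\cdot\|_s$-norm at most~$\delta$. Set
\[
b:=2s+p+5\quad\mbox{and}\quad A:=b+p+3.
\]
Starting from a number $T_0\geq\tau_1$, define
\[
t_i:=T_{i-1}^+\quad\mbox{and}\quad T_i:=t_i^+\quad\mbox{for $i\in\N$.}
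\]
Then $t_i\geq2^iT_0$, $t_i\leq T_{i-1}^2$ and $T_i\leq t_i^2$. Moreover,
Lemma~\ref{gap} gives
\begin{equation}\label{slow}
t_{i+1}\leq t_i^{(1+1/l)^2}\quad\mbox{if $\,t_i\geq\tau_l$.}
\end{equation}
We shall impose finitely many lower bounds on~$T_0$. All constants below are
independent of $T_0$, $i$, $w$ and~$g$.

We call a quantity $r_i\geq 0$ \emph{negligible} if, for each $N\in\N$, there
are constants $C$ and $N'$ such that
\begin{equation}\label{negl}
r_i\leq C\,(1+\|g\|_{N'})\,t_i^{-N}.
\end{equation}
For quantities not involving a group element~$g$, the factor
$1+\|g\|_{N'}$ is omitted. A negligible quantity remains so after
multiplication by a fixed power of~$t_i$. By Lemma~\ref{gap}, the following
are negligible:
\begin{align}
&\|(1-S_{T_i})q(x,y,z)\|_s\quad\mbox{for $x,y,z\in K_{t_i}$,}\label{N1}\\
&\|(1-S_{t_i})q(x,y,z)\|_s\quad\mbox{for $x,y,z\in K_{T_{i-1}}$.}\label{N2}
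\end{align}
\end{numba}

\begin{numba}\label{chain}
For $w\in D^\N$, we set $X_0:=0$ and recursively
\[
\xi_i:=t_i^{-b}S_{t_i}w_i,\qquad Y_i:=X_{i-1}\xi_i,\qquad X_i:=S_{T_i}Y_i.
\]
We claim that, for large~$T_0$, these elements are defined and satisfy
\begin{equation}\label{increment}
X_i\in K_{T_i}\quad\mbox{and}\quad\|X_i-X_{i-1}\|_s\leq t_i^{-1}.
\end{equation}
Assume this for all smaller indices. Then $\|X_{i-1}\|_s\leq1/T_0$ and
$X_{i-1}\in K_{T_{i-1}}\sub K_{t_i}$. By \ref{abc}\,(a),
\begin{equation}\label{xi}
\|\xi_i\|_p\leq Ct_i^{p+1-b},
\end{equation}
and so $\xi_i\in K_{t_i}$ by~(\ref{inK}). Thus $Y_i=q(0,X_{i-1},\xi_i)$ lies in
the chart domain. Since $X_{i-1}=q(0,X_{i-1},0)$, estimate~(\ref{L1}) gives
$\|Y_i-X_{i-1}\|_0\leq Ct_i^{p+1-b}$. In particular, $\|Y_i\|_0\leq1$. Now write
\[
X_i-X_{i-1}=S_{T_i}(Y_i-X_{i-1})-(1-S_{T_i})X_{i-1}.
\]
The $\|\cdot\|_s$-norm of the first term is at most
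$CT_i^{s+1}t_i^{p+1-b}\leq Ct_i^{-2}$. That of the second is negligible,
by~(\ref{N1}). This proves the estimate in~(\ref{increment}) for large~$T_0$.
Hence $\|X_i\|_s\leq1/T_0$, and $X_i\in K_{T_i}$ by~(\ref{inK}).

The claim is established, and (a) holds if $T_0\geq1/\delta$. Each $X_i$ is a
continuous function of $w_1,\ldots,w_i$. We also record that
\begin{equation}\label{XY}
\|X_i-Y_i\|_s\quad\mbox{is negligible,}
\end{equation}
by~(\ref{N1}).
\end{numba}

\begin{numba}\label{tail}
Let $g\in E$ with $\|g\|_{s+2}\leq\delta/2$. We show that
\begin{equation}\label{tail-eq}
r_i:=\sup_{w,w'\in D^\N}
\big\|(1-S_{t_i})\,q(X_{i-1}(w'),g,X_{i-1}(w))\big\|_p
\quad\mbox{is negligible.}
\end{equation}
Put $\tilde g:=S_{T_{i-1}}g$. By \ref{abc}\,(b), the quantity
$\|g-\tilde g\|_s$ is negligible, and it is at most $C/T_0$. For large~$T_0$,
we therefore have $\|\tilde g\|_s\leq\delta$ and $\tilde g\in K_{T_{i-1}}$. If
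$g$ is replaced with~$\tilde g$, the expression in~(\ref{tail-eq}) is
negligible by~(\ref{N2}). By (\ref{L3}) and \ref{abc}\,(a), this replacement
changes it by at most $Ct_i^{p+1}\|g-\tilde g\|_s$, which is negligible as
well.
\end{numba}

\begin{numba}\label{step}
Let $g$ be as in~\ref{tail} and $w\in\Omega$. We wish to define
$w'=\Theta_g(w)$ by the recursion
\begin{equation}\label{recursion}
\rho_0:=g,\qquad w_i':=w_i+t_i^b\rho_{i-1},\qquad
\rho_i:=q(X_i',g,X_i).
\end{equation}
Here $\xi_i',Y_i',X_i'$ are formed from $w'_1,\ldots,w'_i$ as in~\ref{chain}.
For this, we have to ensure that $w'_i\in D$. Write
$a_i:=\sup_{w\in\Omega}\|\rho_i\|_0$.

Assume that $w'_1,\ldots,w'_{i-1}\in D$ have been defined for all
$w\in\Omega$, and that
\begin{equation}\label{hyp}
a_{i-1}\leq t_i^{-A}\quad\mbox{and}\quad r_i\leq t_i^{-A-1}.
\end{equation}
Let $u_i:=S_{t_i}\rho_{i-1}$. Then $\|u_i\|_p\leq Ct_i^{p+1}a_{i-1}$ and
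$\|\rho_{i-1}-u_i\|_p\leq r_i$. For large~$T_0$, it follows that
\begin{equation}\label{small}
\|\rho_{i-1}\|_p+\|u_i\|_p\leq Ct_i^{p+1}a_{i-1}+r_i\leq t_i^{-b-1}.
\end{equation}
Hence
\begin{equation}\label{cost}
\|w_i'-w_i\|_p\leq t_i^{-1}.
\end{equation}
So $w_i'\in D$, and $\rho_i$ is defined. As $\xi_i'=\xi_i+u_i$, we have the
identity
\[
q(Y_i',g,Y_i)=(\xi_i')^{-1}(X_{i-1}')^{-1}g\,X_{i-1}\xi_i
=q(\xi_i+u_i,\rho_{i-1},\xi_i)
\]
in the group~$G$. By (\ref{L2}), (\ref{xi}) and~(\ref{small}),
\[
\|q(Y_i',g,Y_i)\|_0\leq r_i+C\big(t_i^{p+1}a_{i-1}+r_i\big)t_i^{p+1-b}
\leq t_i^{-1}a_{i-1}+2r_i
\]
for large~$T_0$, since $2p+2-b\leq-3$. Decreasing $\delta$ at the outset if
necessary, we may apply~(\ref{L1}) with $y=g$. Together with~(\ref{XY}), it
shows that $\|\rho_i-q(Y_i',g,Y_i)\|_0$ is negligible. We conclude that
(\ref{hyp}) implies
\begin{equation}\label{key}
a_i\leq t_i^{-1}a_{i-1}+r_i',
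\end{equation}
with the negligible quantity
$r_i':=2r_i+C\sup_{D^\N}\|X_i-Y_i\|_s$.
\end{numba}

\begin{numba}\label{choice}
Apply (\ref{negl}) to $r_i'$ with $N:=A+2$, and choose an integer
$M\geq\max\{N',s+2\}$. We now fix $T_0$ so large that all preceding
requirements hold, that
\[
r_i\leq r_i'\leq t_i^{-A-1}\quad\mbox{for all $i\in\N$, whenever
$\|g\|_M\leq\delta/2$,}
\]
and that $2t_i^{-A-1}\leq t_{i+1}^{-A}$ for all $i\in\N$. The last condition
can be met by~(\ref{slow}). Define
\[
V:=\big\{g\in E\colon\|g\|_M<\min\{\delta/2,\,t_1^{-A}\}\big\}.
\]
Let $g\in V$. Then (\ref{hyp}) holds for $i=1$. If it holds for~$i$, then
(\ref{key}) yields $a_i\leq2t_i^{-A-1}\leq t_{i+1}^{-A}$, so that it holds for
$i+1$. Thus (\ref{recursion}) defines a map $\Theta_g\colon\Omega\to D^\N$,
and (\ref{cost}) and (\ref{key}) hold for all~$i$. By induction, $\rho_i$ is a
continuous function of $(g,w_1,\ldots,w_i)\in V\times Q^i$ with values in~$E$,
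which vanishes for $g=e$.
\end{numba}

\begin{numba}
To prove (c), apply Lemma~\ref{shift} with $h_i:=t_i^b\rho_{i-1}$. Since
$p\geq k$,
\[
\ve(g)\leq C\sum_{i=1}^\infty\,\sup_{w\in\Omega}\,t_i^b\|\rho_{i-1}\|_p.
\]
By~(\ref{cost}), the $i$th summand is at most $t_i^{-1}\leq2^{-i}$ for all
$g\in V$. For fixed~$i$, it tends to~$0$ as $g\to e$, by~\ref{choice} and the
compactness of~$Q$. Hence $\ve(g)\to0$.
\end{numba}

\begin{numba}
To prove (b), fix $g\in V$. Constants may now depend on~$g$. Given $N\in\N$,
set $\alpha_i:=t_{i+1}^Na_i$. By~(\ref{key}),
\[
\alpha_i\leq\frac{t_{i+1}^N}{t_i^{N+1}}\,\alpha_{i-1}+t_{i+1}^Nr_i'.
\]
The fraction tends to~$0$ by~(\ref{slow}). The last term tends to~$0$ because
$r_i'$ is negligible and $t_{i+1}\leq t_i^4$. So $(\alpha_i)$ is bounded. As
$N$ was arbitrary and $T_i\leq t_{i+1}$, we get
\begin{equation}\label{rapid}
T_i^Na_i\to0\quad\mbox{for each $N\in\N$.}
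\end{equation}
On the other hand, $X_i,X_i'\in K_{T_i}$. For each~$N$, condition
\ref{abc}\,(c) thus gives $\|\rho_i\|_N\leq CT_i^{N+2}$. Given $n\in\N_0$, we
split $\rho_i$ using the operator $S_{T_i^2}$ and take $N:=2n+5$. Then
\[
\|\rho_i\|_n\leq CT_i^{2n+2}a_i+CT_i^{2(n+1-N)}T_i^{N+2}
=CT_i^{2n+2}a_i+CT_i^{-1}.
\]
By~(\ref{rapid}), the right hand side tends to~$0$. It does not depend on~$w$,
and so (b) holds. Proposition~\ref{technical} is proved. $\,\square$
\end{numba}

\section{Proof of Theorems~\ref{thm-measure}, \ref{thm-reps}
and~\ref{thm-mackey}}

\begin{numba}
\emph{Proof of Theorem}~\ref{thm-measure}. We may assume that $H=\wb{j(G)}$,
a Polish group. For a measure $\sigma$ on~$H$, write $g.\sigma$ for its left
translate by $j(g)$. Choose $n$ such that $j(x)\to e$ as $\|x\|_n\to0$.
By~\ref{lip}, there are $s$ and $\delta$ such that
\[
\|x^{-1}y\|_n+\|yx^{-1}\|_n\leq C\|x-y\|_s\quad
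\mbox{if $\,\|x\|_s,\|y\|_s\leq\delta$.}
\]
Apply Proposition~\ref{technical} with these data. By its part~(a)
and~\ref{complete}, the limit
\[
Z(w):=\lim_{i\to\infty}j(X_i(w))\in H
\]
exists for each $w\in D^\N$. The map $Z$ is Borel, being a pointwise limit of
continuous maps. Part~(b) of the proposition gives
\[
j(g)Z(w)=Z(\Theta_g(w))\quad\mbox{for all $g\in V$ and $w\in\Omega$.}
\]
Hence $\mu_0:=Z_*\bP$ satisfies $\|g.\mu_0-\mu_0\|\leq\ve(g)$ for $g\in V$.
Since translations are isometric, $g\mto g.\mu_0$ is norm continuous on all
of~$G$.

Let $(g_l)_{l\in\N}$ be dense in~$G$ and put
$\mu_1:=\sum_l2^{-l}g_l.\mu_0$. Then $\mu_1$ has full support, and
$g\mto g.\mu_1$ is norm continuous. If $B$ is a Borel set with $\mu_1(B)=0$,
then the continuous function $g\mto(g.\mu_0)(B)$ vanishes at all~$g_l$, hence
everywhere. So $(g.\mu_1)(B)=0$ for all $g\in G$. Thus $\mu_1$ is left
quasi-invariant.

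Finally, let $\mu$ be the image of $\mu_1\otimes\mu_1$ under
$(x,y)\mto xy^{-1}$. It has full support and is invariant under inversion.
Its translate $g.\mu$ is the image of $(g.\mu_1)\otimes\mu_1$. Hence $g.\mu$
is equivalent to~$\mu$ and depends continuously on~$g$. The assertions on
right translates follow by inversion. $\,\square$
\end{numba}

\begin{numba}\label{proof-a}
\emph{Proof of Theorem}~\ref{thm-reps}\,(a). Choose an identity neighbourhood
$W$ with $WWW^{-1}\sub U$, and a mean~$m$ concentrated on~$W$ as in
Corollary~\ref{means}. We regard means as Radon probability measures on the
spectrum of $\LUC(G)$, on which $G$ acts by homeomorphisms. For two such
measures $m_1,m_2$, let
\[
\kappa(m_1,m_2):=\int\Big(\frac{dm_1}{d\sigma}\,\frac{dm_2}{d\sigma}\Big)^{1/2}d\sigma
\]
be their Hellinger affinity, where $\sigma$ is any finite Radon measure
dominating both. The kernel $\kappa$ is $G$-invariant and positive definite,
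and $2-2\kappa(m_1,m_2)\leq\|m_1-m_2\|$. Hence
$\varphi(g):=\kappa(g.m,m)$ is a positive definite function with
$\varphi(e)=1$. It is continuous at~$e$ and therefore continuous.

Let $d$ be a left invariant metric defining the topology of~$G$, scaled so
that $W$ contains the open unit ball around~$e$. The function
$f(x):=\max\{0,1-d(x,W)\}$ belongs to $\LUC(G)$. It equals~$1$ on~$W$ and
vanishes outside~$WW$. If $g\notin U$, then $gW\cap WW=\emptyset$. Thus
$m(f)=1$ and $(g.m)(f)=0$. So $m$ and $g.m$ are mutually singular, and
$\varphi(g)=0$.

Now let $U$ run through a countable basis of identity neighbourhoods, and
let $\pi_0$ be the direct sum of the GNS representations of the corresponding
functions~$\varphi$. Its Hilbert space is separable, as $G$ is separable. If
$\pi_0(g_l)\to1$ strongly, then $\varphi(g_l)\to1$ for each of these
functions, and hence $g_l\to e$. Thus $\pi_0$ is a topological embedding. Its
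image is closed, by~\ref{complete}.
\end{numba}

\begin{numba}\label{operators}
Let $U_1\supseteq U_2\supseteq\cdots$ be a basis of identity neighbourhoods.
Let $m_n$ be a mean concentrated on~$U_n$ as in Corollary~\ref{means}, and
$\ve_n(g):=\|g.m_n-m_n\|$. If $\pi$ is a continuous unitary representation on
a Hilbert space~$\cH$, then its matrix coefficients belong to $\LUC(G)$. So
\[
\langle R_nv,v'\rangle:=m_n\big(x\mto\langle\pi(x)v,v'\rangle\big)
\]
defines contractions $R_n$ of~$\cH$. They commute with the commutant
$\pi(G)'$. As $\|R_nv-v\|\leq\sup_{x\in U_n}\|\pi(x)v-v\|$, we have $R_n\to1$
strongly. Moreover,
\begin{equation}\label{coeff}
\big|\langle(\pi(g)-1)R_nv,v'\rangle\big|\leq
\ve_n(g)\sup_{x\in G}|\langle\pi(x)v,v'\rangle|.
\end{equation}
In particular, in the operator norm,
\begin{equation}\label{normcont}
\|(\pi(g)-1)R_n\|\leq\ve_n(g).
\end{equation}
\end{numba}

\begin{numba}
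\emph{Proof of Theorem}~\ref{thm-reps}\,(b) \emph{and}~(c). Let $\cH$ be
separable and $\Gamma\sub G$ be a countable dense subgroup. Choose a maximal
abelian von Neumann subalgebra of $\pi(\Gamma)'=\pi(G)'$. It is the algebra of
diagonal operators for a decomposition
\[
\cH=\int^\oplus\cH_z\,d\sigma(z),\qquad
\pi|_\Gamma=\int^\oplus\pi_z\,d\sigma(z),
\]
in which almost every $\pi_z$ is an irreducible representation of the abstract
group~$\Gamma$ (see \cite[8.5.2]{Di1}). The $R_n$ commute with the diagonal
operators, and so $R_n=\int^\oplus R_{n,z}\,d\sigma(z)$. We use two facts
from \cite[Part~II, Chapter~2]{Di2}: The norm of a decomposable operator is
the essential supremum of the norms of its components, and a strongly
convergent sequence of decomposable operators has a subsequence whose
components converge strongly almost everywhere.

After passing to a subsequence, almost all~$z$ thus have the property that
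$R_{n,z}\to1$ strongly and, by~(\ref{normcont}),
$\|(\pi_z(\gamma)-1)R_{n,z}\|\leq\ve_n(\gamma)$ for all $n\in\N$ and
$\gamma\in\Gamma$. For such~$z$ and $v\in\cH_z$,
\[
\|\pi_z(\gamma)v-v\|\leq2\|v-R_{n,z}v\|+\ve_n(\gamma)\|v\|.
\]
Letting first $\gamma\to e$ and then $n\to\infty$, we see that
$\pi_z\colon\Gamma\to\UU(\cH_z)$ is continuous for the topology induced
by~$G$. Since $\UU(\cH_z)$ is a Polish group, $\pi_z$ extends to a continuous
unitary representation of~$G$, which is irreducible. Given $g\in G$, choose
$\gamma_l\in\Gamma$ with $\gamma_l\to g$. Then $z\mto\pi_z(g)$ is measurable
as a strong limit of measurable fields, and dominated convergence shows that
$\pi(g)=\int^\oplus\pi_z(g)\,d\sigma(z)$. This proves~(b).

For (c), apply (b) to the faithful representation $\pi_0$
from~\ref{proof-a}. If $g\neq e$, then $\pi_z(g)\neq1$ for all $z$ in a set of
positive measure. $\,\square$
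\end{numba}

\begin{numba}
\emph{Proof of Corollary}~\ref{sharp}. If $E$ is nuclear, then
Theorem~\ref{thm-reps}\,(c) applies. Conversely, every non-nuclear metrizable
locally convex space~$E$ has a discrete subgroup~$\Lambda$ such that the
continuous characters of $E/\Lambda$ do not separate points
(see~\cite{BaB} and \cite[\S6]{Ban}). If $E$ is a tame Fr\'{e}chet space, then
$E/\Lambda$ is a connected tame Lie group modeled on~$E$. It is abelian, so
its irreducible unitary representations are its characters. $\,\square$
\end{numba}

\begin{numba}
\emph{Proof of Theorem}~\ref{thm-mackey}. We verify the criterion of Glasner,
Tsirelson and Weiss \cite[\S2]{GTW} and recall how it is used. Apply
\ref{operators} to the Koopman representation~$\pi$ on $L^2(Y,\lambda)$. For
$f\in L^\infty$ and $f'\in L^2$, we have
$|\langle\pi(x)f,f'\rangle|\leq\|f\|_{L^\infty}\|f'\|_{L^1}$. Hence
$R_nf\in L^\infty$, and (\ref{coeff}) gives
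\[
\|\pi(g)R_nf-R_nf\|_{L^\infty}\leq\ve_n(g)\|f\|_{L^\infty}.
\]
As $R_nf\to f$ in~$L^2$, the elements of $L^\infty$ with a norm continuous
orbit map are dense in~$L^2$. They form a $G$-invariant $C^*$-algebra. Choose
countably many of them which are dense in~$L^2$. Their orbits generate a
unital $C^*$-algebra which is separable, because $G$ is. Its spectrum~$Y'$ is
a compact metrizable space on which $G$ acts continuously. Integration with
respect to~$\lambda$ defines an invariant probability measure~$\lambda'$
on~$Y'$. By density, the Gelfand transform extends to an equivariant
isomorphism $L^\infty(Y,\lambda)\cong L^\infty(Y',\lambda')$ which preserves
integrals. $\,\square$
\end{numba}

\end{document}
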